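# Biplanar graphs are 11-colorable

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph is biplanar if it is the union of two planar graphs. Szeider recently proved that biplanar graphs with independence number at most two are 9-colorable. Without a hypothesis on the independence number, the best known bound has been 12 since Ringel posed the Earth–Moon problem in 1959. We prove that every biplanar graph is 11-colorable. More generally, every $K_9$-free graph of maximum average degree less than 12 is 11-colorable. The proof uses no computer.

## 1. Introduction

The Earth–Moon problem [10] asks for the largest chromatic number of a biplanar graph. The best previous results are the following.

- A biplanar graph on $n\ge3$ vertices has at most $6n-12$ edges, so 12 colors suffice (Ringel [10]).
- Sulanke's graph, the join of $C_5$ and $K_6$, is biplanar and needs 9 colors [5].
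- Every biplanar graph with independence number at most 2 is 9-colorable (Szeider [11], by a computer proof).

Sulanke's graph shows that the number 9 in Szeider's theorem cannot be lowered. The hypothesis, however, confines that theorem to graphs on at most 18 vertices. We remove the hypothesis at the price of two more colors.

**Theorem 1.** *Every biplanar graph is 11-colorable.*

This answers Problem 2 of [1], which is recorded as open in [11]. It also proves the upper bound in Gethner's conjecture [6] that the answer to the Earth–Moon problem is 11. It does not reprove the bound 9 in Szeider's special case, and it leaves the values 9, 10 and 11 possible.

We use only two properties of biplanar graphs: the edge bound, and the fact that $K_9$ is not biplanar [2, 12]. Thus Theorem 1 follows from the next result.

**Theorem 2.** *If $G$ contains no $K_9$ and every nonempty subgraph of $G$ has average degree less than 12, then $G$ is 11-colorable.*

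Equivalently, a $K_9$-free 12-critical graph on $n$ vertices has at least $6n$ edges. The general bound of Kostochka and Yancey [9] gives $(65n-54)/11$ edges, which is not enough for Theorem 1. The improvements in [7, 8] for graphs without large cliques require a much larger chromatic number.

We use a list version of the potential method of [9]. The basic move, familiar from proofs of Brooks' theorem, is to give two neighbors of a vertex the same color. Apart from Hall's theorem, the proof of Theorem 2 needs one outside result.

**Degree-choosability theorem** (Borodin [3]; Erdős, Rubin and Taylor [4]). *Suppose that each vertex of a connected graph has a list of size at least its degree, and that the graph cannot be colored from these lists. Then every block is a complete graph or an odd cycle.*

## 2. A statement about list coloring

We identify a vertex set with the subgraph it induces. We write $e(A)$ for the number of edges inside $A$, $e(A,B)$ for the number between disjoint sets $A$ and $B$, and $A+x$ for $A\cup\{x\}$.

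An *instance* $(H,L)$ consists of an 11-colorable, $K_9$-free graph $H$ with vertex set $V$, together with lists $L(u)\subseteq\{1,\dots,11\}$. A list of size 11 is *full*. A *coloring* is a proper coloring from the lists, whereas an *11-coloring* ignores the lists. Let $f=\sum_u(11-|L(u)|)$.

The instance is *critical* if $V$ has no coloring but every proper subset has one. In that case the *excess* $\xi(u)=d(u)-|L(u)|$ is nonnegative. We call $u$ *low* if $\xi(u)=0$, and write $\xi(A)=\sum_{u\in A}\xi(u)$. The *potential* of $A\subseteq V$ is
$$\rho(A)=\sum_{u\in A}\bigl(2|L(u)|-4\bigr)-3e(A).$$
Summing degrees gives
$$2\rho(V)=-f+3\sum_{u\in V}(1-\xi(u)).\tag{1}$$

A critical instance is *thin* if $f=12$ and every vertex has excess 1. Then $\rho(V)=-6$.

If a critical instance has $H=K_{j+1}$, then by Hall's theorem all lists lie in one set of $j$ colors. Hence $\rho(V)\le(j+1)(j-8)/2$. This bound is $-4$ for $K_1$ and $K_8$, and at most $-7$ for $K_2,\dots,K_7$.

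**Theorem 3.** *Every critical instance satisfies $\rho(V)\le-7$, unless it is thin or $H\in\{K_1,K_8\}$.*

*Proof of Theorem 2 from Theorem 3.* Let $G$ be a counterexample with the fewest vertices, say with $n\ge12$ vertices and $m$ edges. Choose a vertex $z$, and note that $d(z)\ge11$. In $H=G-z$, give the neighbors of $z$ the list $\{2,\dots,11\}$ and all other vertices the full list. This instance is critical, because for each $u\ne z$ the graph $G-u$ has an 11-coloring in which $z$ has color 1. Theorem 3 gives
$$18(n-1)-2d(z)-3(m-d(z))\le-6.$$
So $3m\ge18n-1$, and hence $m\ge6n$, a contradiction. ∎

We start the proof of Theorem 3 with two elementary lemmas. The first is the classical argument for the edge-connectivity of critical graphs. Call $M\subseteq V$ *colorful* if every 11-coloring of $H$ uses all 11 colors on $M$.

**Lemma 4.** *An instance with no coloring has $f\ge11$. If moreover $f\le12$ and a color $c$ is missing from at least three lists, then $\{u:c\notin L(u)\}$ is colorful.*

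*Proof.* Take the 11 classes, possibly empty, of any 11-coloring. They cannot be matched to the colors in a way that respects the lists. By Hall's theorem, for some $1\le j\le11$ there are $j$ classes and $12-j$ colors such that each of these colors is missing from a list in each of these classes. Thus $f\ge j(12-j)\ge11$.

If $f\le12$, then $j\in\{1,11\}$. The assumption on $c$ excludes $j=1$. So some color is missing from a list in every class, and that color must be $c$. ∎

**Lemma 5.** *In a critical instance, let $Q$ be a $K_8$, let $x\notin Q$, and let $b\in Q$ be a non-neighbor of $x$, which exists since $H$ is $K_9$-free. Then $x$ has at most $1+\xi(x)+\xi(b)$ low neighbors in $Q$. Consequently $e(x,Q)\le1+\xi(x)+\xi(Q)$.*

*Proof.* Let $A$ be the set of these low neighbors, and suppose $|A|\ge2+\xi(x)+\xi(b)$. Color $V\setminus(A+x+b)$. Each vertex of $A$ has at least $|A|+1$ colors left. The vertices $x$ and $b$ have at least $|A|-\xi(x)$ and $|A|-\xi(b)$ colors left. These two numbers are positive and sum to at least $|A|+2$.

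Fix $a\in A$ and a set of $|A|+1$ colors left at $a$. We can color $x$ and $b$ using at most one color of this set. Now color $A$ greedily, with $a$ last. This colors $H$, a contradiction.

The last assertion follows because $x$ has at most $\xi(Q-b)$ non-low neighbors in $Q$. ∎

## 3. A minimal counterexample

From now on, $(H,L)$ is a counterexample to Theorem 3 with the fewest vertices. Then $\rho(V)\ge-6$ and $H$ is not complete. There is a low vertex, since otherwise (1) and Lemma 4 would force all excesses to be 1 and, by parity, $f=12$.

Put $\partial(A)=e(A,V\setminus A)$. For a set $A$ and for disjoint sets $W,R$, define
$$h(A)=\rho(A)-\partial(A)=\sum_{u\in A}\bigl(|L(u)|-4-\xi(u)\bigr)-e(A),$$
$$\theta(W,R)=\rho(W)-2e(W,R).$$
With $U=V\setminus(R\cup W)$, we have
$$h(R\cup W)=h(R)+\theta(W,R)-e(W,U).\tag{2}$$

Let $\varphi$ be a coloring of a nonempty set $R$. For $u\notin R$, let $L^\varphi(u)$ be $L(u)$ minus the colors of the neighbors of $u$ in $R$. A *piece* for $\varphi$ is a minimal set $W\subseteq V\setminus R$ to which $\varphi$ does not extend. Then $(W,L^\varphi)$ is a smaller critical instance, so Theorem 3 applies to it. The piece is *ordinary* if this instance is not thin, $K_1$ or $K_8$.

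A vertex $u\in W$ is *clean* if its neighbors in $R$ have distinct colors, all in $L(u)$. The piece is *clean* if all its vertices are. For a clean piece, $\theta(W,R)$ equals the potential of $(W,L^\varphi)$. Otherwise it is smaller by at least 2. Hence
$$\theta(W,R)\le\begin{cases}-4&\text{for every piece},\\-6&\text{for a thin piece},\\-7&\text{for an ordinary piece.}\end{cases}$$

If $W$ is any $K_8$ disjoint from $R$, put $\omega(u)=7-|L(u)|+e(u,R)=\xi(u)-e(u,U)$ and $\omega=\sum_{u\in W}\omega(u)$. Direct calculation gives
$$\theta(W,R)=-4-2\omega,\qquad h(W)=\partial(W)-4-2\xi(W).\tag{3}$$
If this $W$ is a piece, then its lists $L^\varphi(u)$ lie in a set $P$ of seven colors. So $\omega(u)\ge0$, with equality exactly when $u$ is clean and $L^\varphi(u)=P$.

**Lemma 6.** *Let $\emptyset\ne R\subsetneq V$ and $U=V\setminus R$. Then $h(R)\ge-2$. If $h(R)\le0$, then one of the following holds:*

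*(a) $|U|=1$;*

*(b) $U$ is a $K_8$ and $h(R)\ge2\xi(U)-2$;*

*(c) $h(R)=0$, $U$ is a clean thin piece for a coloring of $R$, and every vertex of $U$ has excess 1 in $H$.*

*Proof.* Color $R$ and take a piece $W$. By (2), $h(R)\ge h(R\cup W)+4$. Since $h(V)\ge-6$, downward induction on $|R|$ gives $h(R)\ge-2$. It also gives $h(R)\ge2$ unless $W=U$.

If $W=U$, then $h(R)\ge-6-\theta(U,R)$. So $h(R)\le0$ forces $U$ to be $K_1$, $K_8$, or clean and thin. The inequality in (b) follows from (3). In (c), cleanness implies that excesses in the piece equal those in $H$. ∎

In particular, $h(A)\ge-6$ for every $A\subseteq V$. Also, (c) cannot occur when $U$ contains a low vertex.

**Lemma 7.** *Let $W$ be a clean thin piece for a coloring $\varphi$ of $R$. Let $Y$ be the set of vertices of $R$ with a neighbor in $W$. Suppose some $y\in Y$ has at least three neighbors in $W$, and put $c=\varphi(y)$. Then all of $Y$ has color $c$, and one of the following holds:*

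*(i) for every $c'\ne c$, there is a coloring of $W$ in which no neighbor of $Y$ has color $c'$;*

*(ii) all lists $L(u)$, $u\in W$, are full, $e(W,Y)=12$, and the neighbors of $Y$ in $W$ form a colorful set of $H[W]$.*

*If $|Y|=1$, then (i) holds.*

*Proof.* By Lemma 4, the set $M=\{u\in W:c\notin L^\varphi(u)\}$ is colorful in $H[W]$.

No 11-element subset $M'\subseteq M$ is colorful. Otherwise, remove $c$ from the full list on $M'$ and use full lists on the rest of $W$. These lists contain the lists $L^\varphi$ and admit no coloring. They form a critical instance of potential $-4$ on at least 11 vertices, contrary to minimality.

Thus $|M|=12$, and no other color is missing from any list of the piece. In particular all of $Y$ has color $c$. Let $M_1\subseteq M$ be the set of neighbors of $Y$ in $W$. By cleanness, each vertex of $M_1$ has a full list in $L$ and exactly one neighbor in $Y$.

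If $M_1=M$, then (ii) holds. Otherwise $M_1$ is not colorful. Then Lemma 4, applied with $c'$ forbidden on $M_1$ and $c$ forbidden on $M\setminus M_1$, gives (i). Finally, (ii) with $|Y|=1$ would contradict the 11-colorability of $H$. ∎

**Lemma 8.**

*(a) Every vertex $u$ satisfies $|L(u)|\ge5+\xi(u)$.*

*(b) If $v$ is low, $x\ne v$ and $c\in L(x)$, then $H-v$ has a coloring in which $x$ has color $c$.*

*(c) If $v$ is low and $x$ is adjacent to $v$, then $L(x)\subseteq L(v)$.*

*Proof.* (a) Suppose $h(\{u\})=|L(u)|-4-\xi(u)\le0$, and apply Lemma 6 with $U=V-u$. If $|U|=1$, then $H=K_2$, which is complete. If $U$ is a $K_8$, then (2), (3) and Lemma 5 give
$$\rho(V)=d(u)-8-2\xi(u)-2\xi(U)\le-7.$$
In the remaining case $d(u)\ge|L(u)|\ge4$, and Lemma 7(i) yields a coloring of $H$. Each case is a contradiction.

(b) Suppose not. Coloring $x$ with $c$ gives a piece $W$ that avoids $v$. By (a), $W$ is not $K_1$. Put $U=V\setminus(W+x)$, $t=e(x,W)$ and $\varepsilon=e(W,U)$. By (2),
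$$\beta:=h(W+x)+\varepsilon+\xi(x)=|L(x)|-4+\theta(W,\{x\}).$$

Suppose first that $W$ is a $K_8$. Then $\varepsilon\le\xi(W)$, so (3) and Lemma 5 give $h(W)\le t-4-\xi(W)\le\xi(x)-3$. As $V\setminus W$ contains $v$ and $x$, Lemma 6 gives $h(W)\ge1$ or $h(W)\ge2\xi(x)-2$. The latter is impossible, so $\xi(x)\ge4$ and $h(W+x)\le|L(x)|-12<0$.

By Lemma 6, $U$ is $\{v\}$ or a $K_8$ with $\xi(U)=0$. In both cases $e(x,U)\le1+\xi(x)$, whence $|L(x)|\le t+1\le8$. This gives $h(W+x)\le-4$, contrary to Lemma 6.

So $W$ is thin or ordinary. Hence $\beta\le1$, with equality only if $W$ is clean and thin. We claim that
$$W\text{ is clean and thin},\qquad\varepsilon=0,\qquad\xi(x)\le1.\tag{4}$$
This is immediate if $h(W+x)\ge1$. If $U=\{v\}$, then $\varepsilon\ge4$ by (a), so $h(W+x)\le-3$, which is impossible. It remains to consider the case that $U$ is a $K_8$ and $h(W+x)\ge2\xi(U)-2$. Lemma 5 and (3) give
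$$\varepsilon+\xi(x)\ge\partial(U)-1-\xi(U)=h(U)+3+\xi(U),$$
and therefore $\beta\ge h(U)+1+3\xi(U)$.

Thus $h(U)\le0$, and we apply Lemma 6 to the set $U$, whose complement is $W+x$. If $W+x$ were a $K_8$, Lemma 5 would give $|L(x)|\le8+\xi(U)$. Then $\beta\le\xi(U)-2$, whereas $h(U)\ge-2$ gives $\beta\ge3\xi(U)-1$. So case (c) holds: $h(U)=0$ and all vertices of $W+x$ have excess 1. Then $\beta=1$, so $W$ is clean and thin. This means $\xi(u)=1+e(u,U)$ for $u\in W$, so $\varepsilon=0$. This proves (4).

By (4), $h(W)=t-6$, so $t\ge4$. Color $U$. At least $t-\xi(x)\ge3$ colors remain for $x$. Choose one different from $c$ and extend to $W$ by Lemma 7(i). This colors $H$, a contradiction.

(c) A coloring of $H-v$ that gives $x$ a color outside $L(v)$ would extend to $v$. Now apply (b). ∎

## 4. The neighborhood of a low vertex

Let $\ell\le11$ be the smallest list size of a low vertex. By Lemma 8(c), adjacent low vertices have equal lists. Take a component $T$ of the subgraph of low vertices whose lists have size $\ell$. Coloring $H-T$ and applying the degree-choosability theorem shows that the blocks of $T$ are cliques or odd cycles.

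Fix a vertex $v\in T$ that is not a cut vertex of $T$, and let $N$ be its neighborhood in $H$. Thus $|N|=\ell$. There are two cases.

- *Clique case:* the low vertices of $N$ form a clique, possibly empty.
- *Cycle case:* $N$ has exactly two low vertices $p,q$, and they are nonadjacent.

All lists on $N$ lie in $L(v)$. Any two of them intersect, since by Lemma 8 each equals $L(v)$ or has size at least 6. Call a vertex of $N$ *universal* if it is adjacent to all other vertices of $N$. Not every vertex of $N$ is universal, since otherwise $N+v$ would be an uncolorable clique and $H$ would be complete.

A coloring of a subset of $V-v$ is *good* if two vertices of $N$ have the same color. A good coloring of $H-v$ would extend to $v$. Hence **every good coloring has a piece avoiding $v$.** We will collect such pieces until we obtain a set on which $h$ is too small.

A *state* is a pair $(X,I)$ of disjoint subsets of $V-v$ with $\emptyset\ne X\subseteq N$. For a state we write
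$$R=X\cup I,\qquad U=V\setminus R,\qquad s=|R\cap N|.$$
Let $k(X)$ be the number of low vertices in $X$. Define
$$\Lambda=h(R)+e(I,U)+\xi(X)=\sum_{x\in X}(|L(x)|-4)-e(X)+\theta(I,X),\tag{5}$$
$$\Psi=\Lambda+k(X)=h(R)+e(I,U)+\sum_{x\in X}\max\{1,\xi(x)\}.\tag{6}$$
The two expressions in (5) agree by (2). The second shows that:

- adding a set $W\subseteq U-v$ to $I$ changes $\Lambda$ by $\theta(W,R)-e(W,I)$;
- adding $y\in N\setminus R$ to $X$ changes $\Lambda$ by $|L(y)|-4-e(y,R)-e(y,I)$.

A state is *saturated* if no enlargement of $I$ decreases $\Lambda$. To *saturate* a state, enlarge $I$ as long as this strictly decreases $\Lambda$. In a saturated state no coloring of $R$ has a piece avoiding $v$, so $R$ has no good coloring. A vertex $y\in N\setminus R$ is *available* if $R+y$ has a good coloring.

**Lemma 9.** *If a state has $U\ne\{v\}$ and $\Lambda\le\max\{\ell-4,\,2\ell-12\}$, then $h(R)\ge1$.*

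*Proof.* Otherwise, by Lemma 6, $U$ is a $K_8$ with $j=\xi(U)\le1$ and $h(R)\ge2j-2$. Then $s=\ell-7\ge|X|\ge1$. Every low vertex has degree at least $\ell$, so $\partial(U)\ge(8-j)s$. By Lemma 5,
$$e(I,U)+\xi(X)\ge\partial(U)-(1+j)|X|\ge(7-2j)s.$$
Hence $\Lambda\ge2j-2+(7-2j)s\ge5s$. This exceeds both $\ell-4=s+3$ and $2\ell-12=2s+2$. ∎

**Lemma 10.** *In a saturated state the following hold.*

*(a) If $z\in N\setminus R$ is not available, then $|L(z)|-e(z,R)\le\ell-s$.*

*(b) Let $x\in R\cap N$ and $z\in N\setminus R$ be nonadjacent, with $e(z,I)=0$. For every $c\in L(x)\cap L(z)$, there is a coloring of $R+z$ in which $x$ and $z$ both have color $c$. In particular, $z$ is available.*

*(c) If $x,z\in N\setminus I$ are distinct and nonadjacent, and $I+x+z$ has no good coloring, then $e(x,I)+e(z,I)\ge|L(x)\cap L(z)|$.*

*Proof.* (a) A coloring of $R$ uses $s$ distinct colors of $L(v)$ on $R\cap N$, and none of them remains at $z$.

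(b) By Lemma 8(b), color $R$ so that $x$ has color $c$. No other vertex of $X$ has color $c$, so $z$ can take it.

(c) Color $I$. No common color can remain at $x$ and $z$. ∎

## 5. Adding an available vertex

**Lemma 11.** *Let $(X,I)$ be saturated and let $y$ be available. Assume $\Lambda\le\ell-4$ and $\Lambda+k(X+y)\le\ell-2$. Then there is a saturated state $(X+y,I')$ with $I'\supsetneq I$ and*
$$\Lambda(X+y,I')\le\Lambda(X,I).$$
*The inequality is strict if $y$ has a neighbor in $R$, or if $I'\setminus I$ contains a universal vertex.*

*Proof.* Take a good coloring $\varphi$ of $R+y$. Exactly one vertex $x\in R\cap N$ has the color $c=\varphi(y)$. Let $W$ be a piece for $\varphi$ avoiding $v$. Put $R'=(R+y)\cup W$, $U'=V\setminus R'$ and $\mu=|L(y)|-e(y,R)$. Passing to the state $(X+y,I\cup W)$ changes $\Lambda$ by
$$\Delta=\mu-4+\theta(W,R+y)-e(W+y,I)\le3.\tag{7}$$

If $R'$ has a good coloring, then adding a further piece makes the total change at most $-1$, and we finish by saturating. We also finish by saturating if $\Delta<0$, or if
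$$\Delta=0,\qquad e(y,R)=0,\qquad W\text{ is clean}.\tag{8}$$
Indeed, a universal vertex is adjacent to both $x$ and $y$, so a clean $W$ contains none.

So assume that **$R'$ has no good coloring, $\Delta\ge0$, and (8) fails.** We derive a contradiction.

By (7), $W$ is not ordinary. Since $(X,I)$ is saturated,
$$0\le\theta(W,R)=\theta(W,R+y)+2e(y,W).$$
So $W$ is not $K_1$, and $e(y,W)\ge3$ if $W$ is thin.

### Case 1: $W$ is thin

By (7) and our assumptions, $W$ is clean, $e(W+y,I)=0$ and $|L(y)|=11$. In particular $\ell=11$. Lemma 7 applies, with $Y\subseteq\{x,y\}$.

Suppose alternative (i) of Lemma 7 holds. Choose $c'\in L(x)-c$. By Lemma 10(b), color $R+y$ so that $x$ and $y$ have color $c'$. This extends to a good coloring of $R'$, a contradiction. So alternative (ii) holds.

Consider the state $(\{x,y\},W)$, and put $U_0=V\setminus(W+x+y)$. Its value of $\Lambda$ is $|L(x)|-3\le8$. We have $U_0\ne\{v\}$, because $d(x)+d(y)\ge16$ while $e(W,\{x,y\})=12$. Lemma 9 and (5) give
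$$e(W,U_0)+\xi(x)+\xi(y)\le|L(x)|-4.\tag{9}$$

Take a coloring $\psi$ of $H-v$. It uses each of the 11 colors exactly once on $N$. Name the colors so that $\psi(x)=1$ and $\psi(y)=2$. For $z\in\{x,y\}$, every color of $L(z)-\psi(z)$ appears on a neighbor of $z$, since otherwise recoloring $z$ gives a good coloring of $H-v$. Hence at most $\xi(z)$ colors of $L(z)$ appear on two or more neighbors of $z$.

Let $i\in L(x)\setminus\{1,2\}$. By (ii), some $z\in\{x,y\}$ has a neighbor of color $i$ in $W$. Interchange the colors $\psi(z)$ and $i$ on $W+z$. This respects the lists, but it cannot produce a good coloring of $H-v$. So one of the following holds under $\psi$:

- the vertex of $N$ with color $i$ lies in $W$, which gives an edge from $W$ to $v$;
- some edge between $W$ and $U_0-v$ has ends colored $\psi(z)$ and $i$;
- $z$ has a second neighbor of color $i$, outside $W$.

Different colors $i$ give different edges or different repeated colors. So the left side of (9) is at least $|L(x)|-2$, a contradiction.

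### Case 2: $W$ is a $K_8$

Use $P$ and $\omega$ as in (3), relative to the colored set $R+y$. Then
$$0\le\Delta=\mu-8-2\omega-e(W+y,I).\tag{10}$$
So $\mu\ge8$ and $\omega\le1$. All lists $L^\varphi(u)$ on $W$ equal $P$, except that one of them may lack one color.

*Step 1: recoloring $y$.* Let $L'$ denote the lists that remain when only $R$ is colored by $\varphi$. On $W$ they lie in $P+c$. By saturation, $W$ is colorable from $L'$. Hence $c\notin P$, and some $a\in W$ has $c\in L'(a)$. Every such $a$ is adjacent to $y$. Let $b\in W$ be any non-neighbor of $y$. Then $L'(b)\subseteq P$ and $|L'(b)|\ge7-\omega$.

For any such $a,b$ and any $c'\in L'(y)$, the coloring of $R$ extends to $R'$ in each of two situations.

- If $c'\in L'(b)$, give $y$ and $b$ color $c'$, give $a$ color $c$, and color the other six vertices from $P-c'$.
- If $c'\notin P+c$, give $y$ color $c'$, give $a$ color $c$, and color the other seven vertices from $P$.

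Since $R'$ has no good coloring, every color of $L'(y)$ that is used on $R\cap N$ lies in $(P+c)\setminus L'(b)$. This set has at most $1+\omega$ elements. Hence $\mu\le|L'(y)|\le\ell-s+1+\omega$, and
$$0\le\Delta\le\ell-s-7-\omega-e(W+y,I).\tag{11}$$

Moreover, no $z\in W\cap N$ is clean. A clean $z$ could serve as $a$ if it is adjacent to $y$, and as $b$ otherwise. The lists $L'(y)$ and $L'(b)$ intersect, as their sizes are at least 8 and 6. So the first extension above would give $z$ the color of $x$ or of $y$.

Therefore $|W\cap N|\le1$. Since $\ell-s\ge7$, it follows that $U'\ne\{v\}$.

*Step 2: $W$ contains a low vertex with no neighbor in $I$.* The state $(X+y,I\cup W)$ has value $\Lambda+\Delta\le2\ell-12$. So $h(R')\ge1$ by Lemma 9. Put $\sigma=\sum_{z\in X+y}\max\{0,\xi(z)-1\}$. We have $e(I,U')\ge|I\cap N|$ and $e(W,U')=\xi(W)-\omega$. Thus (6) gives
$$\ell-2+\Delta\ \ge\ \Psi(X+y,I\cup W)\ \ge\ s+2+\sigma+\xi(W)-\omega.$$
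Together with (11), this yields
$$\xi(W)+e(W,I)+\sigma\le2(\ell-s)-11.\tag{12}$$

It suffices to show that $\xi(W)+e(W,I)\le7$. For $s\ge2$ this follows from (12).

Let $s=1$, so that $X=\{x\}$. We have $e(W,I)\le2$, since otherwise (10) implies (8). A vertex of $W$ adjacent to both $x$ and $y$ is not clean, so $e(W,\{x,y\})\le8+\omega$. Therefore $\partial(W)\le8+e(W,I)+\xi(W)$, and (3) gives
$$h(W)\le4+e(W,I)-\xi(W).$$
The complement of $W$ contains $v$ and the nonadjacent pair $x,y$, so $h(W)\ge1$ by Lemma 6. Hence $\xi(W)\le5$, as required.

*Step 3: the contradiction.* Let $u\in W$ be low with no neighbor in $I$. Then $\omega(u)=0$. So the neighbors of $u$ in $X+y$ have distinct colors, all among the $s$ colors used on $R\cap N$. By the choice of $\ell$,
$$\ell\le|L(u)|=7+e(u,X+y)\le7+s.\tag{13}$$
Comparison with (11) gives $\ell=s+7$ and $\Delta=\omega=e(W+y,I)=0$. If $s=1$, then (8) holds. So $s\ge2$, and we can choose $z\in(R\cap N)-x$.

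Now (13) holds with equality for every low vertex of $W$. Hence $z\in X$, and $z$ is adjacent to all the low vertices of $W$. Let $m$ be their number, and let $b'\in W$ be a non-neighbor of $z$. Lemma 5 gives $m\le1+\xi(z)+\xi(b')$, while $\xi(W)\ge\xi(b')+7-m$. So $\xi(z)+\xi(W)\ge6$. But (12) gives $\xi(W)+\xi(z)-1\le3$, a contradiction. ∎

## 6. Proof of Theorem 3

### 6.1. Building a final state

Choose a non-universal vertex $x_0\in N$ with the smallest list, and write $|L(x_0)|=\ell-\delta$. In the cycle case, break ties in favor of a vertex adjacent to $p$ or $q$.

Start with the state $(\{x_0\},\emptyset)$, which has $\Lambda=\ell-\delta-4$, and saturate it. While some vertex is available, apply Lemma 11, choosing a non-low available vertex whenever there is one.

The hypotheses of Lemma 11 hold throughout. Indeed, $\Lambda$ never increases. In the cycle case, $k(X+y)\le2$. In the clique case, every low vertex entering $X$ after the first has a neighbor in $X$, so $\Lambda$ drops at that step. Thus $\Psi\le\ell-\delta-3$ throughout in the clique case.

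The process ends in a saturated state with no available vertex and with
$$\Lambda\le\ell-\delta-4,\qquad\Psi\le\ell-\delta-2.\tag{14}$$

**Lemma 12.** *In the final state, either $\Psi\le\ell-3$, or $N\setminus R$ is nonempty and contains no low vertex.*

*Proof.* Suppose $\Psi=\ell-2$. Then we are in the cycle case, $p,q\in X$, $\delta=0$, and $\Lambda$ never decreased. It remains to exclude $N\subseteq R$, so assume this holds.

No vertex is universal, since $\Lambda$ would have decreased when it entered $R$. So every vertex of $N$ was a candidate for $x_0$. If $p$ or $q$ had a neighbor in $N$, then $x_0$ would be adjacent to one of them, and $\Lambda$ would have decreased when that one entered $X$. Hence $p$ and $q$ have no neighbors in $N$.

Say $q$ entered $X$ after $p$, and consider the state just before that step. No non-low vertex was available. By Lemma 10(b) with $x=p$, each non-low vertex of $N\setminus R$ had a neighbor in $I$. So each of the $\ell-2$ non-low vertices $z\in N$ contributed at least 1 to $e(I,U)+\xi(X)$: through its excess if $z\in X$, through the edge $zv$ if $z\in I$, and through an edge to $I$ otherwise. Also $h(R)\ge1$ by Lemma 9. Thus $\Lambda\ge\ell-1$, a contradiction. ∎

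From now on, $(X,I)$ is the final state.

### 6.2. At most five vertices of $N$ lie outside $R$

Suppose $\ell-s\ge6$. By Lemma 9, $h(R)\ge1$.

Let $N_0$ be the set of vertices of $N\setminus R$ with no neighbor in $I$. Each vertex of $N\setminus N_0$ contributes at least 1 to the last two terms of (6). So $\Psi\ge1+\ell-|N_0|$, and (14) gives
$$|N_0|\ge\delta+3.$$
By Lemma 10(b), each vertex of $N_0$ is adjacent to all of $R\cap N$. Hence $R\cap N=X$ and $|X|=s$.

Suppose $s=1$. Let $x_0$ have $m\ge1$ non-neighbors in $N-x_0$, and let $z$ be one of them. Each has a neighbor in $I$, so $e(I,U)\ge e(z,I)+m-1$. Also $d(x_0)\ge e(x_0,I)+\ell-m$. By Lemma 10(c),
$$\xi(x_0)+e(I,U)\ge|L(x_0)\cap L(z)|+\ell-|L(x_0)|-1\ge|L(z)|-1\ge\ell-\delta-1.$$
This contradicts (14).

So $s\ge2$, and hence $I\ne\emptyset$. The complement of $I$ contains $N+v$, which has at least nine vertices. Thus $h(I)\ge1$ by Lemma 6. Summing degrees over $X$ gives
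$$h(R)=h(I)+e(X)+e(X,U)-4s-2\xi(X),$$
and therefore
$$2\Lambda=h(R)+h(I)+e(X)+e(X,U)+2e(I,U)-4s.$$

For $z\in N\setminus R$, put $\tau(z)=e(z,R)+e(z,I)$. Counting also the $s$ edges from $X$ to $v$, we obtain $2\Lambda\ge2-3s+\sum_z\tau(z)$. By (14),
$$\sum_{z\in N\setminus R}(\tau(z)-2)\le5(s-2)-2\delta.\tag{15}$$

Always $\tau(z)\ge2$, and $\tau(z)=s$ on $N_0$. If $\delta\ge2$, then $|N_0|\ge5$, which contradicts (15). So $\delta\le1$.

It follows that $\tau(z)\ge s$ for every $z\in N\setminus R$. This is clear if $z$ is adjacent to all of $X$. Otherwise $z$ is non-universal and has a neighbor in $I$, and Lemma 10(a) gives $e(z,R)\ge s-\delta$. Hence (15) yields $6(s-2)\le5(s-2)-2\delta$, so $s=2$ and $\delta=0$.

Now $X=\{x_0,y\}$. These two vertices are nonadjacent, because $y$ was available when $R\cap N=\{x_0\}$. Both have the list $L(v)$, so $e(X,I)\ge\ell$ by Lemma 10(c). Each of the $\ell-1$ vertices of $(N\setminus R)+v$ has at least two neighbors in $R$. Thus
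$$\xi(X)+e(I,U)=e(X,I)+\partial(R)-2\ell\ge\ell-2,$$
again contradicting (14). Therefore $\ell-s\le5$.

### 6.3. The final contradiction

For $R\subseteq S\subseteq V-v$, put
$$\Phi(S)=h(S)+|S\cap N|,\qquad\mu_S(z)=|L(z)|-e(z,S).$$
By (6), $\Phi(R)\le\Psi$. By Lemma 10(a), $\mu_S(z)\le5$ for all $z\in N\setminus S$. Adding such a vertex $z$ to $S$ changes $\Phi$ by
$$\mu_S(z)-3-\xi(z)\le2-\xi(z).\tag{16}$$
Adding a piece $W$ that avoids $v$ decreases $\Phi$ by at least 4. This follows from (2), since every vertex of $W\cap N$ has an edge to $v$.

Choose $S$ maximal subject to $R\subseteq S\subseteq V-v$ and $\Phi(S)\le\ell-3$. If there is no such set, take $S=R$. By (14) and Lemma 12, in either case:

- **(A)** every $S'$ with $S\subsetneq S'\subseteq V-v$ has $\Phi(S')\ge\ell-2$;
- **(B)** $\Phi(S)-\xi(Z)\le\ell-3$ for $Z=N\setminus S$, and for every nonempty $Z\subseteq N\setminus S$.

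By (A), (B) and (16), every $z\in N\setminus S$ has $\mu_S(z)\ge4$. If $Z\subseteq N\setminus S$ has one or two elements, then $\Phi(S\cup Z)\le\ell+1$. So $S\cup Z$ has no good coloring, since adding a piece would contradict (A).

Let $j=|N\setminus S|\le5$, and fix a coloring $\varphi$ of $S$. If $j\ge1$, the preceding paragraph shows that $\varphi$ is not good. It also shows that each list $L^\varphi(z)$, $z\in N\setminus S$, is a subset of size at least 4 of the $j$-element set $L^\varphi(v)$. Hence $\mu_S(z)\le j$, and any two of these lists intersect. Any two vertices of $N\setminus S$ are therefore adjacent, since otherwise they could be given the same color.

Thus $Q=(N\setminus S)+v$ is a clique on $j+1$ vertices, and $\mu_S(u)\le j$ for all $u\in Q$. This also holds when $j=0$. By (B), $h(S)-\xi(Q)\le j-3$. Consequently
$$h(S\cup Q)\le(j-3)+(j+1)(j-4)-\binom{j+1}{2}=\frac{j(j-5)}2-7\le-7.$$
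This contradicts the bound $h\ge-6$ noted after Lemma 6. Theorem 3 follows, and with it Theorems 2 and 1. ∎
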